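\documentclass[11pt]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{Graphical allocation with deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In graphical allocation the bins are the $n$ vertices of a $d$-regular $k$-edge-connected graph, and each ball must be put at one end of a random edge. We let an oblivious adversary delete balls. We give a strategy that never moves a ball and whose maximum load at any given time is at most $m/n+O((d/k)\log^2n)$ with high probability, where $m$ is the largest number of balls that have been present at once. The additive term depends neither on $m$ nor on the elapsed time, whereas the earlier bound of Bansal and Kuszmaul grows with $m$. The strategy keeps each Haar coefficient of the load vector dominated in the convex order by a Markov chain in which an insertion is the time reversal of a deletion. We also show that, for large $m$, a history independent strategy has additive term $\Omega(\sqrt n)$ on the cycle.
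\end{abstract}
\maketitle

\section{Introduction}

\subsection{Two choices on a graph}

Let $G=(V,E)$ be a $d$-regular $k$-edge-connected graph on $n\ge2$ vertices, with $k\ge1$. Parallel edges are allowed and loops are not. We regard the vertices as bins. At each time $t=1,2,\dots$ an adversary either inserts a new ball or deletes a specified ball that is present. An inserted ball receives a uniformly random edge, independently of the past. A \emph{strategy} must put the ball at one of the two ends of this edge, and the ball stays there until it is deleted. One may think of servers joined by a network, and of jobs that can run on two adjacent servers and leave at arbitrary times.

The adversary is \emph{oblivious}: the sequence of operations is fixed in advance, and does not depend on the edges or on the decisions of the strategy. The strategy learns the operations one at a time. All probabilities refer to the edges and to the coins of the strategy.

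We name a ball by the time of its insertion. Let $B_t$ be the set of balls present after operation $t$, and let $x_t(v)$ be the number of them in bin $v$. Put
\begin{equation}\label{eq:counts}
s_t=|B_t|,\qquad m_t=\max_{u\le t}s_u,\qquad j_t=m_t-s_t,
\end{equation}
with $s_0=0$. The \emph{overload} at time $t$ is $\max_vx_t(v)-m_t/n$, and the \emph{gap} is $\max_vx_t(v)-\min_vx_t(v)$. The overload is measured from the peak $m_t$ because deleting a random half of the balls creates fluctuations of order $\sqrt{m_t/n}$, whatever the strategy has done.

\subsection{Background and main result}

On the complete graph without deletions, the greedy strategy chooses the less loaded bin. Azar, Broder, Karlin and Upfal~\cite{ABKU} proved that its overload is $O(\log\log n)$ for $n$ balls. Berenbrink, Czumaj, Steger and V\"ocking~\cite{BCSV} showed that this remains true for any number $m$ of balls. Independence of $m$ is the main advantage over a single random choice, whose overload grows like $\sqrt m$.

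Kenthapadi and Panigrahy~\cite{KP} introduced the graphical model. Peres, Talwar and Wieder~\cite{PTW} proved that the greedy gap is $O(\log n)$ on expanders, again for every $m$. For general graphs, Bansal and Feldheim~\cite{BF} gave a different strategy with gap $O((d/k)\log^4n\log\log n)$. They also proved a lower bound $\Omega(d/k+\log n)$ on the gap of any strategy, where $k$ is the edge connectivity. These results do not allow deletions.

Deletions change the problem when $m$ is much larger than $n$. Bansal and Kuszmaul~\cite{BK} showed that an oblivious adversary can force the greedy strategy to have overload $\Omega(\sqrt m)$, already with four bins. They designed a strategy with overload $O(\log m)$ on the complete graph, and extended it to general graphs with an overload that is polylogarithmic in $m$. Their analysis couples the process with an ideal one. The coupling can fail at each insertion, and the adversary may keep a misplaced ball for as long as it likes, so the failure probability has to decrease with $m$. This leaves the following question. Does every graph admit a strategy for insertions and deletions whose overload is independent of $m$, and within a factor polylogarithmic in $n$ of the bounds without deletions?

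We answer this question affirmatively.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $d$-regular $k$-edge-connected graph on $n\ge2$ vertices there is a randomized strategy, depending only on the graph, such that for every sequence of operations fixed in advance, every $T$ and every $\tau\ge0$, with probability at least $1-e^{-\tau}$,
\begin{equation}\label{eq:main}
\max_v\Big|x_T(v)-\frac{s_T}n\Big|\le C\,\frac dk\,(\log n)(\log n+\tau)+C\sqrt{\frac{m_T-s_T}n\,(\log n+\tau)} .
\end{equation}
Consequently, with the same probability,
\begin{equation}\label{eq:overload}
\max_vx_T(v)\le\frac{m_T}n+C\,\frac dk\,(\log n)(\log n+\tau).
\end{equation}
\end{theorem}

Without deletions $m_T=s_T$, and~\eqref{eq:main} bounds the gap by $O((d/k)\log^2n)$, which improves the bound of~\cite{BF}. On expanders and on tori of fixed dimension at least two, the factor $(d/k)\log n$ can be replaced by a constant (Proposition~\ref{prop:examples}), and the gap then matches the lower bound of~\cite{BF}. If an upper bound on $m_T$ is known, the strategy has a polynomial-time version (Proposition~\ref{prop:efficient}). We do not determine the best power of $\log n$ for general graphs, and we do not treat the reinsertion model of~\cite{BK}, in which a deleted ball may return with the same edge.

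The natural defence against an oblivious adversary is history independence: the joint law of the bins of the present balls should depend only on which balls are present. The ideal process of~\cite{BK} has this property. Our second result shows that no strategy with this property can satisfy Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:HI}
Let $G$ be a cycle of even length $n\ge14400$, and let $m$ be sufficiently large in terms of $n$. Suppose that $m$ labelled balls are inserted, and that under some strategy the joint law of their bins does not depend on the order of insertion. Then, with probability at least $1-e^{-n/4}$, some load exceeds $m/n+\lfloor\sqrt n/120\rfloor$.
\end{theorem}

\subsection{Ideas of the proof}

As in~\cite{BF}, we split $V$ recursively, and bias each new ball towards one side of every split. The imbalances across the splits are the Haar coefficients of the load vector. The strategy of Section~\ref{sec:strategy} has two properties:
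\begin{enumerate}[label=(P\arabic*),leftmargin=3.2em]
\item in every run, the biases are small enough to be realized by a choice between the ends of a random edge;
\item at every time, each Haar coefficient is a fixed multiple of a conditional expectation of a random variable with an explicit law.
\end{enumerate}
Property (P1) has no exceptional event, and this is why $m$ does not appear in the bound.

The variable in (P2) comes from an auxiliary chain, which we call a \emph{shadow}. It consists of an integer $Z$ and an independent label for each present ball. A deletion subtracts a label from $Z$. An insertion runs this step backwards in time, so the law of the shadow forgets the order of the operations, like that of the stone game in~\cite{BK}. We give $Z$ exponential tails, which makes the drift of the reversed step bounded.

Theorem~\ref{thm:HI} shows that the actual loads cannot forget the order in this way. We therefore ask only that they be dominated by the shadows in the convex order. Lei~\cite{Lei} used convex domination, maintained online together with a constraint that holds in every run, for the carpooling problem; see also~\cite{KRR}. There the dominating law is a fixed Gaussian and the moves are obtained by a separation argument. Here the dominating law follows the operations, and we write down a martingale coupling explicitly. The bias of a split is the conditional expectation of the drift of its shadow, given the bins chosen so far.

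A load is a combination of the $O(\log n)$ Haar coefficients on one branch, and the shadows of these coefficients are dependent. Section~\ref{sec:branch} shows that their exponential moments nevertheless multiply, up to a constant in the exponent. The proof uses the fact, established in Section~\ref{sec:onedim}, that changing one label by one changes the future value of $Z$ by at most one. Section~\ref{sec:hierarchy} constructs the splits from spanning trees, using a different tree at each level. Theorem~\ref{thm:HI} is proved in Section~\ref{sec:HI}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. For $f\in\R^V$ and $S\subseteq V$ we write $f(S)=\sum_{v\in S}f(v)$, and $\partial(S)$ is the number of edges of $G$ with exactly one end in $S$.

A probability vector $p$ on $V$ is \emph{feasible} if some randomized rule for choosing an end of a uniformly random edge produces a vertex with law $p$. The following criterion is standard.

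\begin{lemma}\label{lem:feasible}
A vector $p\in\R^V$ with $p(V)=1$ is a feasible probability vector if and only if
\begin{equation}\label{eq:feasible}
\Big|p(S)-\frac{|S|}n\Big|\le\frac{\partial(S)}{dn}\qquad\text{for all }S\subseteq V.
\end{equation}
\end{lemma}
\begin{proof}
The fraction of edges with both ends in $S$ is $|S|/n-\partial(S)/(dn)$. By passing to complements, \eqref{eq:feasible} is equivalent to the statement that $p(S)$ is at least this fraction for every $S$. This is clearly necessary. It implies $p\ge0$, and it is Hall's condition for sending mass $1/|E|$ from each edge to its ends so that $v$ receives $p(v)$. Hence it is sufficient, and a rule can be found by a maximum flow computation.
\end{proof}

A \emph{hierarchy} is a rooted binary tree of subsets of $V$, with root $V$ and singleton leaves, in which every internal node $A$ is the disjoint union of two children $L_A,R_A$, each of size at least $|A|/4$. We identify the hierarchy with its set $\cH$ of $n-1$ internal nodes. The \emph{branch} of $v$ is $\cH_v=\{A\in\cH:v\in A\}$. For $A\in\cH$ put
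\[
\chi_A=\frac{|R_A|}{|A|}\one_{L_A}-\frac{|L_A|}{|A|}\one_{R_A},\qquad
\ell_A=\|\chi_A\|_2^2=\frac{|L_A||R_A|}{|A|}.
\]
The Haar functions $\chi_A$ take values in $[-1,1]$ and form an orthogonal basis of $\{f:f(V)=0\}$. Thus, with $X_t^A=\langle x_t,\chi_A\rangle$,
\begin{equation}\label{eq:haar}
x_t(v)-\frac{s_t}n=\sum_{A\in\cH_v}\frac{\chi_A(v)}{\ell_A}X_t^A .
\end{equation}
We have $\max\{1/2,3|A|/16\}\le\ell_A\le n/4$. Along a branch the sizes start from at least $2$ and grow by factors of at least $4/3$, so
\begin{equation}\label{eq:branch}
(4/3)^{|\cH_v|}\le n,\qquad\sum_{A\in\cH_v}\frac1{\ell_A}\le11 .
\end{equation}

\section{The strategy}\label{sec:strategy}

\subsection{Hierarchies of small congestion}

For $S\subseteq V$ and $A\in\cH$ let
\[
\delta_A(S)=\frac{\chi_A(S)}{\ell_A}=\frac{|S\cap L_A|}{|L_A|}-\frac{|S\cap R_A|}{|R_A|}.
\]

\begin{definition}
The \emph{congestion} of a hierarchy is
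\[
\kappa(\cH)=\max_{\emptyset\ne S\subsetneq V}\ \frac d{\partial(S)}\sum_{A\in\cH}|\delta_A(S)| .
\]
\end{definition}

Taking for $S$ a single vertex shows that $\kappa(\cH)\ge1$.

\begin{theorem}\label{thm:hierarchy}
Every $d$-regular $k$-edge-connected graph on $n\ge2$ vertices has a hierarchy of congestion $O((d/k)\log n)$.
\end{theorem}

The proof is given in Section~\ref{sec:hierarchy}.

\subsection{The shadow chain}\label{sec:shadow}

Fix $r,c\in(0,1/4]$. Define probability measures on $\Z$ by
\[
\nu(\pm1)=r,\quad\nu(0)=1-2r,\qquad\pi_0(z)=\tanh(c/2)\,e^{-c|z|},\qquad\pi_j=\pi_0*\nu^{*j}.
\]
For $j\ge0$, $z\in\Z$ and $y\in\{-1,0,1\}$ put
\begin{equation}\label{eq:Q}
Q_j(y\mid z)=\frac{\nu(y)\,\pi_j(z+y)}{\pi_{j+1}(z)},\qquad\mu_j(z)=\sum_yy\,Q_j(y\mid z).
\end{equation}
Since $\nu$ is symmetric, $Q_j(\cdot\mid z)$ is a probability measure.

\begin{lemma}\label{lem:Q}
For all $j,z,y$ we have $\frac12\nu(y)\le Q_j(y\mid z)\le2\nu(y)$ and $|\mu_j(z)|\le3cr$. If $Z$ has law $\pi_j$ and $|\theta|\le c/2$, then
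\begin{equation}\label{eq:mgf}
\E e^{\theta Z}\le\tfrac43\exp(2rj\theta^2).
\end{equation}
\end{lemma}
\begin{proof}
The measure $\pi_j$ is an average of translates of $\pi_0$. Hence $\pi_j(z\pm1)/\pi_j(z)$ lies in $[e^{-c},e^c]$, and so does $\pi_{j+1}(z)/\pi_j(z)$. The first claim follows from $e^{2c}\le2$. Moreover,
\[
|\mu_j(z)|=r\,\frac{|\pi_j(z+1)-\pi_j(z-1)|}{\pi_{j+1}(z)}\le r(e^c-e^{-c})e^c\le3cr .
\]
The moment generating function of $\pi_0$ is $(\cosh c-1)/(\cosh c-\cosh\theta)$. It is at most $4/3$ because $\cosh\theta-1\le(\cosh c-1)/4$. That of $\nu$ is $1+2r(\cosh\theta-1)\le\exp(2r\theta^2)$.
\end{proof}

Fix a sequence of operations. The state of the \emph{shadow chain} at time $t$ is an integer $Z_t$ together with a label $Y_i\in\{-1,0,1\}$ for each $i\in B_t$. Initially $Z_0$ has law $\pi_0$.
\begin{itemize}[leftmargin=2em]
\item If operation $t$ deletes ball $i$, put $N_t=0$ and $Z_t=Z_{t-1}-Y_i$.
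\item If operation $t$ is an insertion, let $N_t$ be a fresh variable with law $\nu$ when $j_{t-1}=0$, and let $N_t=0$ otherwise. Put $Z_t^-=Z_{t-1}+N_t$, draw $Y_t$ from $Q_{j_t}(\cdot\mid Z_t^-)$, and put $Z_t=Z_t^-+Y_t$.
\end{itemize}
By construction,
\begin{equation}\label{eq:Zsum}
Z_T=Z_0+\sum_{t\le T}N_t+\sum_{i\in B_T}Y_i .
\end{equation}

\begin{lemma}\label{lem:law}
At every time $t$, the variables $Z_t$ and $Y_i$, $i\in B_t$, are independent. The variable $Z_t$ has law $\pi_{j_t}$ and every label has law $\nu$.
\end{lemma}
\begin{proof}
We use induction on $t$. After a deletion $j_t=j_{t-1}+1$, and $Z_{t-1}-Y_i$ has law $\pi_{j_{t-1}}*\nu=\pi_{j_t}$ and is independent of the remaining labels.

At an insertion, either $j_t=j_{t-1}-1$ or $j_t=j_{t-1}=0$. In both cases $Z_t^-$ has law $\pi_{j_t+1}$. The pair $(Z_t^-,Y_t)$ is independent of the older labels, and by~\eqref{eq:Q},
\[
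\Pr(Z_t=w,\,Y_t=y)=\pi_{j_t+1}(w-y)\,Q_{j_t}(y\mid w-y)=\pi_{j_t}(w)\,\nu(y).\qedhere
\]
\end{proof}

\subsection{Definition of the strategy}\label{sec:def}

Fix a hierarchy $\cH$. Put $\Lambda=24\kappa(\cH)$ and, for $A\in\cH$,
\[
r_A=\frac{\ell_A}n\le\frac14,\qquad c_A=\frac1{\Lambda\ell_A}\le\frac1{12}.
\]
Each $A\in\cH$ has a shadow with parameters $r_A,c_A$, whose variables carry the superscript $A$. Let $J_t$ be the bin of ball $t$, and let $\cJ_t$ be the $\sigma$-field generated by the bins of all balls inserted up to time $t$, including deleted ones. For $\xi\in[-1,1]$, let $\rho_\xi$ be the law on $\{-1,0,1\}$ with mass $|\xi|$ at the sign of $\xi$ and the remaining mass at $0$. Its mean is $\xi$.

We define the joint law of the bins and the shadows recursively. The variables $Z_0^A$ are independent. Deletions act as in Section~\ref{sec:shadow}. An insertion at time $t$ has three stages.
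\begin{enumerate}[label=(\roman*),leftmargin=2.6em]
\item Draw the variables $N_t^A$, independently of each other and of the past. Write $Q_t^A$ for the law $Q_{j_t}(\cdot\mid Z_t^{A,-})$ of the shadow $A$, and $\mu_t^A$ for its mean.
\item Put
\begin{equation}\label{eq:bias}
\beta_t^A=4\,\E[\mu_t^A\mid\cJ_{t-1}],\qquad p_t=\frac1n\one_V+\sum_{A\in\cH}\frac{\beta_t^A}{\ell_A}\chi_A .
\end{equation}
Given everything generated so far, draw $J_t$ from $p_t$.
\item Given everything generated so far, draw the labels $Y_t^A$ independently, $Y_t^A$ from
\begin{equation}\label{eq:kernel}
\frac14\,\rho_{\chi_A(J_t)}+\Big(Q_t^A-\frac14\sum_{v\in V}p_t(v)\,\rho_{\chi_A(v)}\Big).
\end{equation}
\end{enumerate}

The vector $p_t$ is a function of the first $t$ operations and the earlier bins. The \emph{strategy} computes it, and chooses an end of the edge of ball $t$ by a rule that produces the law $p_t$. It does not sample the shadows; they serve to define the conditional expectations in~\eqref{eq:bias}.

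\begin{proposition}\label{prop:strategy}
The construction is well defined, and has the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=2.6em]
\item In every run, $p_t$ is feasible and $1/(2n)\le p_t(v)\le3/(2n)$ for all $v$.
\item Given everything generated before $J_t$, the label $Y_t^A$ has law $Q_t^A$. In particular, each shadow is a copy of the chain of Section~\ref{sec:shadow}.
\item For all $T$ and $A$ we have $X_T^A=4\,\E[Z_T^A\mid\cJ_T]$.
\end{enumerate}
\end{proposition}
\begin{proof}
Lemma~\ref{lem:Q} gives $|\beta_t^A|\le12c_Ar_A=12/(\Lambda n)$. Therefore $p_t(V)=1$ and
\[
\Big|p_t(S)-\frac{|S|}n\Big|\le\frac{12}{\Lambda n}\sum_{A\in\cH}|\delta_A(S)|\le\frac{\partial(S)}{2dn}.
\]
Lemma~\ref{lem:feasible} and the case $S=\{v\}$ prove (a).

Next we check that~\eqref{eq:kernel} is a probability measure. Its total mass is one. By (a), the measure $\sum_vp_t(v)\rho_{\chi_A(v)}$ has mass at most $\frac32r_A$ at each of $\pm1$, and it has mass at most $1$ at $0$. By Lemma~\ref{lem:Q}, $Q_t^A(\pm1)\ge r_A/2$ and $Q_t^A(0)\ge1/4$. So the term in parentheses is nonnegative. Averaging~\eqref{eq:kernel} over $J_t$ gives $Q_t^A$, which proves (b).

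Orthogonality of the Haar functions gives $\langle p_t,\chi_A\rangle=\beta_t^A$. Hence the mean of~\eqref{eq:kernel} is
\begin{equation}\label{eq:mean}
\tfrac14\chi_A(J_t)+\mu_t^A-\tfrac14\beta_t^A .
\end{equation}
The probability of a history up to time $T$ is a product of factors $p_t(J_t)$, which depend only on the bins, and of the transition probabilities of the shadows. Thus, conditionally on $\cJ_T$, the shadows are obtained by running their rules forwards with the bins as parameters. The rules up to any given moment involve only the bins chosen before that moment. It follows that $Z_0^A$ and the $N_t^A$ have conditional mean zero, and that
\[
\E[\mu_t^A\mid\cJ_T]=\E[\mu_t^A\mid\cJ_{t-1}]=\tfrac14\beta_t^A\qquad(t\le T).
\]
By~\eqref{eq:mean}, $\E[Y_t^A\mid\cJ_T]=\frac14\chi_A(J_t)$. The set $B_T$ is not random and $X_T^A=\sum_{i\in B_T}\chi_A(J_i)$, so (c) follows from~\eqref{eq:Zsum}.
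\end{proof}

\section{Concentration along a branch}\label{sec:branch}

Proposition~\ref{prop:strategy} and Lemma~\ref{lem:law} control each Haar coefficient separately. Adding these bounds in~\eqref{eq:haar} would cost an extra factor $\log n$. In this section we control their sum directly. Throughout, $\varepsilon=1/2000$.

\subsection{Two estimates}

The first estimate concerns a single shadow chain, and is proved in Section~\ref{sec:onedim}.

\begin{lemma}\label{lem:stable}
Let operation $t\le T$ be an insertion, and let $\theta\in\R$. Fix $Z_t^-$ and the labels of the older balls, and let $\Phi(y)$ be the expectation of $e^{\theta Z_T}$ when the chain continues from $Y_t=y$. Then $\Phi(y)\le e^{2|\theta|}\Phi(y')$ for all $y,y'\in\{-1,0,1\}$.
\end{lemma}

The second estimate says that functions attached to different nodes of a branch are nearly orthogonal, because the nodes shrink geometrically.

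\begin{lemma}\label{lem:product}
Let $J$ have a law $p$ on $V$ with $1/(2n)\le p(w)\le3/(2n)$ for all $w$, and fix $v\in V$. For $A\in\cH_v$, let $f_A\colon V\to[-1/2,1/2]$ be constant on each of $L_A$, $R_A$ and $V\setminus A$, with $\E f_A(J)=0$. If $\sum_A\|f_A\|_\infty\le1$, then
\[
\E\prod_{A\in\cH_v}\big(1+f_A(J)\big)^\varepsilon\le1 .
\]
\end{lemma}
\begin{proof}
Write $\|\cdot\|$ for the norm of $L^2(p)$. Let $A'\in\cH_v$ lie $h\ge1$ levels below $A\in\cH_v$, and let $D$ be the child of $A$ containing $A'$. Let $\alpha$ be the value of $f_A$ on $D$, and $\alpha'$ the value of $f_{A'}$ outside $A'$. The function $f_{A'}-\alpha'$ is supported on $A'\subseteq D$ and has mean $-\alpha'$. Hence
\[
\E f_Af_{A'}=\E f_A(f_{A'}-\alpha')=-\alpha\alpha'.
\]
Clearly $|\alpha|\le\|f_A\|/\sqrt{p(D)}$. Since $f_{A'}$ has mean zero,
\[
|\alpha'|\,p(V\setminus A')=|\E f_{A'}\one_{A'}|\le\sqrt{p(A')}\,\|f_{A'}\| .
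\]
Now $p(V\setminus A')\ge1/8$ and $p(A')/p(D)\le3(3/4)^{h-1}$, so
\[
|\E f_Af_{A'}|\le8\sqrt3\,(3/4)^{(h-1)/2}\|f_A\|\,\|f_{A'}\| .
\]
Put $F=\sum_Af_A$ and $W=\sum_Af_A^2$. Summing over pairs gives
\[
\E F^2\le\Big(1+\frac{16\sqrt3}{1-\sqrt3/2}\Big)\E W\le210\,\E W .
\]
We have $|F|\le1$ and $0\le W\le1$. We use $\log(1+x)\le x-x^2/4$ for $|x|\le1/2$, and $e^x\le1+x+x^2$ for $|x|\le1$. They give
\[
\prod_A(1+f_A)^\varepsilon\le e^{\varepsilon(F-W/4)}\le1+\varepsilon(F-W/4)+\varepsilon^2(2F^2+W/8).
\]
The expectation of the right side is at most $1-(\varepsilon/4-421\varepsilon^2)\E W\le1$.
\end{proof}

\subsection{The exponential moment of a load}

\begin{proposition}\label{prop:joint}
Fix $v\in V$ and $T\ge0$, and put $w_A=\chi_A(v)/\ell_A$. For $|\theta|\le1/(2\Lambda)$,
\[
\E\exp\Big(\varepsilon\theta\sum_{A\in\cH_v}w_AZ_T^A\Big)\le\Big(n\exp\big(22j_T\theta^2/n\big)\Big)^\varepsilon .
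\]
\end{proposition}
\begin{proof}
Put $\theta_A=\theta w_A$, so that $|\theta_A|\le c_A/2$. At any moment up to time $T$, let $\Phi_A$ be the expectation of $\exp(\theta_AZ_T^A)$ for the shadow chain continued from its current state. We treat stages (ii) and (iii) of an insertion as one step. By Proposition~\ref{prop:strategy}(b), $\Phi_A$ is a positive martingale in the filtration generated by all the bins and shadows. We claim that $\prod_{A\in\cH_v}\Phi_A^\varepsilon$ is a supermartingale.

A deletion does not change $\Phi_A$. When the variables $Z_0^A$ or $N_t^A$ are drawn, the changes are independent for different $A$, and the claim follows from the concavity of $x^\varepsilon$.

It remains to consider stages (ii) and (iii). Condition on everything generated before $J_t$, and let $G_A$ be the factor by which $\Phi_A$ is multiplied. Then $\E G_A=1$, and Lemma~\ref{lem:stable} gives $e^{-c_A}\le G_A\le e^{c_A}$. Let
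\[
f_A(w)=\E[G_A\mid J_t=w]-1 .
\]
This function has mean zero under $p_t$. By~\eqref{eq:kernel} it depends on $w$ only through $\chi_A(w)$. Also $\|f_A\|_\infty\le2c_A\le1/6$, and $\sum_A2c_A\le22/\Lambda<1$ by~\eqref{eq:branch}. The variables $G_A$ are independent given $J_t$. Concavity and Lemma~\ref{lem:product} therefore give
\[
\E\prod_AG_A^\varepsilon\le\E\prod_A\big(1+f_A(J_t)\big)^\varepsilon\le1 .
\]
This proves the claim.

We compare the product at time $T$ with its value before any variable is drawn. By Lemma~\ref{lem:law} and~\eqref{eq:mgf},
\[
\E\prod_Ae^{\varepsilon\theta_AZ_T^A}\le\prod_A\Big(\E e^{\theta_AZ_T^A}\Big)^\varepsilon\le\prod_A\Big(\tfrac43\exp(2r_Aj_T\theta_A^2)\Big)^\varepsilon .
\]
Finally $r_A\theta_A^2\le\theta^2/(n\ell_A)$, and~\eqref{eq:branch} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:haar} and Proposition~\ref{prop:strategy}(c),
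\[
x_T(v)-\frac{s_T}n=4\,\E\Big[\sum_{A\in\cH_v}w_AZ_T^A\Bigm|\cJ_T\Big].
\]
Jensen's inequality and Proposition~\ref{prop:joint} give, for $|\theta|\le1/(2\Lambda)$,
\begin{equation}\label{eq:loadmgf}
\E\exp\Big(\frac{\varepsilon\theta}4\Big(x_T(v)-\frac{s_T}n\Big)\Big)\le n\exp\big(22j_T\theta^2/n\big).
\end{equation}
Let $u=\tau+\log(2n^2)$ and $\theta=\min\{1/(2\Lambda),\sqrt{un/(22j_T)}\}$, where the second term is omitted if $j_T=0$. The right side of~\eqref{eq:loadmgf} is at most $ne^u$. Markov's inequality, applied with $\pm\theta$, shows that $|x_T(v)-s_T/n|\ge8u/(\varepsilon\theta)$ has probability at most $2ne^{-u}$. We sum over $v$ and use $u\le3(\log n+\tau)$. With probability at least $1-e^{-\tau}$,
\begin{equation}\label{eq:general}
\max_v\Big|x_T(v)-\frac{s_T}n\Big|\le C'\kappa(\cH)(\log n+\tau)+C'\sqrt{\frac{j_T}n(\log n+\tau)},
\end{equation}
where $C'$ is absolute. Taking $\cH$ from Theorem~\ref{thm:hierarchy} gives~\eqref{eq:main}. The last term in~\eqref{eq:general} is at most $j_T/n+C'^2(\log n+\tau)/4$. Since $s_T+j_T=m_T$, this gives~\eqref{eq:overload}.
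\end{proof}

\subsection{A polynomial-time version}

The conditional expectation in~\eqref{eq:bias} can be replaced by an average over simulated shadows.

\begin{proposition}\label{prop:efficient}
Suppose that $\cH$, its congestion, and an integer $M\ge\sup_tm_t$ are given. Then~\eqref{eq:general} holds, with a larger absolute constant, for a strategy that uses $\operatorname{poly}(n,d,M)$ real arithmetic operations and random draws per operation.
\end{proposition}
\begin{proof}
The strategy now samples $M$ copies of each shadow, using stages (i) and (iii) with fresh randomness for each copy. A bar denotes the average over the copies. In stage (ii) it uses $\beta_t^A=4\bar\mu_t^A$. Each value $\pi_j(z)$ is a sum of $2j+1$ explicit terms, so the running time is polynomial.

The proofs of Proposition~\ref{prop:strategy}(a),(b) and Proposition~\ref{prop:joint} use only that $\beta_t^A$ is determined before $J_t$ and satisfies $|\beta_t^A|\le12c_Ar_A$. They therefore apply to each copy. By~\eqref{eq:Zsum},
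\[
\tfrac14X_T^A=\bar Z_T^A-\bar Z_0^A-\Xi^A,\qquad
\Xi^A=\sum_{t\le T}\bar N_t^A+\sum_{i\in B_T}\big(\bar Y_i^A-\tfrac14\chi_A(J_i)\big).
\]
At most $m_T+s_T\le2M$ summands of $\Xi^A$ are not identically zero. Given everything generated before it, each of them is an average of $M$ independent variables with values in intervals of length $2$. Its conditional mean is zero, by~\eqref{eq:mean} and the choice of $\beta_t^A$. Hoeffding's lemma gives $\E\exp(\lambda\Xi^A)\le\exp(\lambda^2)$ for all $\lambda\in\R$.

Let $|\theta|\le1/(2\Lambda)$. Since $\sum_A|w_A|\le11$, convexity gives
\[
\E\exp\Big(-\varepsilon\theta\sum_Aw_A\Xi^A\Big)\le\exp\big((11\varepsilon\theta)^2\big)\le n .
\]
By convexity again, Proposition~\ref{prop:joint} holds for the averages $\bar Z_T^A$ and $\bar Z_0^A$. H\"older's inequality for the three terms yields~\eqref{eq:loadmgf} with $12$ in place of $4$, and the rest of the proof is unchanged.
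\end{proof}

\section{A coupling in one dimension}\label{sec:onedim}

We return to a single shadow chain. We first compare the labels drawn at two adjacent values of $Z$.

\begin{lemma}\label{lem:adjacent}
For all $j$ and $z$ there is a coupling of $Y\sim Q_j(\cdot\mid z+1)$ and $Y'\sim Q_j(\cdot\mid z)$ with $Y-Y'\in\{-1,0\}$.
\end{lemma}
\begin{proof}
The sequences $\pi_0$ and $\nu$ are log-concave and have no internal zeros. Convolution preserves this property~\cite{Hog}, so $\pi_j$ is log-concave. The ratio $Q_j(y\mid z+1)/Q_j(y\mid z)$ is proportional to $\pi_j(z+y+1)/\pi_j(z+y)$, and is therefore nonincreasing in $y$. Thus the quantile coupling has $Y\le Y'$. By Lemma~\ref{lem:Q}, the events $Y=-1$ and $Y'=1$ each have probability at most $2r\le1/2$. They are therefore disjoint under this coupling.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Run two copies of the chain from time $t$, the first with $Y_t=y+1$ and the second with $Y'_t=y$. It suffices to couple them so that $|Z_T-Z'_T|\le1$, for then $e^{-|\theta|}\le\Phi(y+1)/\Phi(y)\le e^{|\theta|}$.

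Consider the list consisting of the differences $Y_i-Y'_i$ for the present balls and one extra entry $Z'-Z$. We maintain the following property: either the list is zero, or its only nonzero entries are one $+1$ and one $-1$. This holds at time $t$.

Deleting ball $i$ removes its entry and adds it to the extra entry, which preserves the property. At an insertion we use the same variable $N$ in both copies. If the extra entry is $0$, we give the new ball the same label in both. If it is $-1$, then $Z=Z'+1$ and we use Lemma~\ref{lem:adjacent}. Either the new entry is $0$ and the extra entry stays $-1$, or the new entry is $-1$ and the extra entry becomes $0$. The case $+1$ is symmetric. Thus the property holds at time $T$, and $|Z_T-Z'_T|\le1$.
\end{proof}

\section{Proof of the hierarchy theorem}\label{sec:hierarchy}

We use two known results. By the theorem of Nash-Williams and Tutte~\cite{NW,Tut}, a $2h$-edge-connected graph has $h$ edge-disjoint spanning trees. By Karger's sampling theorem~\cite{Kar}, there is an absolute constant $C_1\ge6$ with the following property. If $G$ is $k$-edge-connected and $q=C_1(\log n)/k\le1$, then $G$ has a spanning subgraph in which every cut $S$ has between $\frac12q\,\partial(S)$ and $\frac32q\,\partial(S)$ edges.

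Put $H=\lfloor\log_2n\rfloor$. For a spanning tree $\Gamma$, let $\partial_\Gamma(S)$ be the number of its edges with exactly one end in $S$.

\begin{lemma}\label{lem:trees}
There are spanning trees $\Gamma_0,\dots,\Gamma_{H-1}$ of $G$, not necessarily distinct, such that
\[
\sum_{h<H}\partial_{\Gamma_h}(S)=O\Big(\frac{\log n}k\Big)\partial(S)\qquad\text{for all }S\subseteq V.
\]
\end{lemma}
\begin{proof}
Suppose that $k\le C_1\log n$. The graph has $\max\{1,\lfloor k/2\rfloor\}\ge k/3$ edge-disjoint spanning trees. Using them in cyclic order, we use each edge at most $3H/k+1=O((\log n)/k)$ times.

If $k>C_1\log n$, take Karger's subgraph. Its edge connectivity is at least $qk/2\ge3\log n\ge2H$, so it has $H$ edge-disjoint spanning trees. Together they have at most $\frac32q\,\partial(S)$ edges in the cut $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
We build the hierarchy from the leaves. At level $h$, for $0\le h\le H$, the set $V$ is partitioned into $\lfloor n/2^h\rfloor$ clusters. One is \emph{exceptional} and has size in $[2^h,2^{h+1})$. The others are \emph{regular}, have size $2^h$, and each has a representative vertex. At level $0$ the clusters are the singletons, one of which is declared exceptional. At level $H$ the only cluster is $V$.

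Let $h<H$. If the number of clusters is even, merge the exceptional cluster with one regular cluster. If it is odd, merge the exceptional cluster with two regular clusters, one after the other. In each of these merges both parts have at least a quarter of the union. The result is the exceptional cluster of level $h+1$.

An even number of regular clusters remain. Pair them so that the paths of $\Gamma_h$ between paired representatives have minimum total length. These paths are edge-disjoint: if two of them shared an edge, pairing their ends on each side of that edge would reduce the total. Merge each pair $(L,R)$ into a regular cluster, and keep the representative of $L$.

Fix $\emptyset\ne S\subsetneq V$. For a regular cluster $A$ with representative $a$, put
\[
\eta(A)=\frac{|S\cap A|}{|A|}-\one_S(a),
\]
and let $D_h$ be the sum of $|\eta(A)|$ over the regular clusters of level $h$. Then $D_0=0$. For a pair $(L,R)$ with representatives $a,a'$, let $\sigma=\one_S(a)-\one_S(a')$. We have
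\[
\delta_{L\cup R}(S)=\eta(L)-\eta(R)+\sigma,\qquad\eta(L\cup R)=\tfrac12\big(\eta(L)+\eta(R)-\sigma\big).
\]
Since the paths are edge-disjoint, at most $\partial_{\Gamma_h}(S)$ pairs of level $h$ have $\sigma\ne0$. Thus these pairs contribute at most $D_h+\partial_{\Gamma_h}(S)$ to $\sum_A|\delta_A(S)|$, and
\[
D_{h+1}\le\tfrac12\big(D_h+\partial_{\Gamma_h}(S)\big).
\]
Summing the last inequality gives $\sum_{h<H}D_h\le\sum_{h<H}\partial_{\Gamma_h}(S)$. The exceptional merges of level $h$ contribute at most $2\le2\partial_{\Gamma_h}(S)$. Altogether,
\[
\sum_{A\in\cH}|\delta_A(S)|\le4\sum_{h<H}\partial_{\Gamma_h}(S),
\]
and Lemma~\ref{lem:trees} completes the proof.
\end{proof}

Some graphs have hierarchies of bounded congestion. For them, \eqref{eq:general} gives overload $O(\log n)$.

\begin{proposition}\label{prop:examples}
If $\partial(S)\ge\varphi d\min\{|S|,n-|S|\}$ for all $S$, then every hierarchy has congestion at most $11/\varphi$. A torus of dimension $D\ge2$, whose side is a power of two and at least $4$, has a hierarchy of congestion at most $8D$.
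\end{proposition}
\begin{proof}
By~\eqref{eq:branch}, $\sum_A|\delta_A(S)|\le\sum_{v\in S}\sum_{A\in\cH_v}1/\ell_A\le11|S|$. Since $\delta_A(V\setminus S)=-\delta_A(S)$, the first claim follows.

For the torus, repeatedly halve a longest side of each box. If a box $A$ has longest side $2w$, all its sides are at least $w$, so $|A|\ge2w^2$. Join each vertex of $L_A$ to its translate in $R_A$ by a straight path of length $w$. Every edge lies on at most $w$ of these paths. If $\partial_A(S)$ counts the edges of the cut $S$ inside $A$, then
\[
|\delta_A(S)|\le\frac{2w}{|A|}\,\partial_A(S)\le\sqrt{2/|A|}\;\partial_A(S).
\]
Boxes of equal size are disjoint. Summing over the sizes $2,4,8,\dots$ gives $\sum_A|\delta_A(S)|\le4\partial(S)$, and $d=2D$.
\end{proof}

\section{History independent strategies}\label{sec:HI}

On the cycle, a strategy has almost no influence on whether a ball lands in a given half. The proof below shows that, under history independence, the loads in that half are then nearly as likely to be level after a random set of its balls is removed as they were before. But the removal adds noise to every bin.

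\begin{proof}[Proof of Theorem~\ref{thm:HI}]
Put $\lambda=m/n$, $h=n/2$, $g=\lfloor\sqrt n/120\rfloor\ge1$, $u=800g^2$ and $t=uh$. Terms $o(1)$ tend to zero as $m\to\infty$ with $n$ fixed, uniformly over strategies. Let $x$ be the final load vector, and let $\alpha=\Pr(\max_vx(v)\le\lambda+g)$. Fix an arc $S$ of $h$ vertices, and let
\[
\cN=\Big\{y\in\Z^S:\sum_{v\in S}|y(v)-\lambda|\le2gn\Big\}.
\]
If $\max_vx(v)\le\lambda+g$, then $x|_S\in\cN$, because the loads have mean $\lambda$. The unit cubes centered at the points of $\cN$ lie in an $\ell_1$ ball of radius $(4g+1/2)h$, so
\begin{equation}\label{eq:N}
|\cN|\le\frac{((8g+1)h)^h}{h!}\le(9eg)^h .
\end{equation}

Let $U$ be a uniformly random set of $t$ balls, independent of the allocation. Let $y\in\Z^S$ count the balls outside $U$ in the bins of $S$. Define
\[
F_{\rm in}=\{y\in\cN,\text{ all balls of }U\text{ are in }S\},\qquad
F_{\rm out}=\{y\in\cN,\text{ no ball of }U\text{ is in }S\}.
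\]
When $\max_vx(v)\le\lambda+g$, at least $m/2-gh$ balls lie outside $S$. Hence
\[
\Pr(F_{\rm out})\ge(1-o(1))\,\alpha\,2^{-t}.
\]

Now fix $U$. By hypothesis we may assume that its balls are inserted last. By Lemma~\ref{lem:feasible}, each of them lands in $S$ with conditional probability between $1/2-1/n$ and $1/2+1/n$, given all earlier bins. Conditioning on the bins of the balls outside $U$, and then averaging over $U$, we obtain
\begin{equation}\label{eq:in-lower}
\Pr(F_{\rm in})\ge\Big(\frac{n-2}{n+2}\Big)^t\Pr(F_{\rm out})\ge(1-o(1))\,e^{-4u}\alpha\,2^{-t}.
\end{equation}

For an upper bound, condition on the whole allocation, and fix $y_0\in\cN$. The event $F_{\rm in}\cap\{y=y_0\}$ requires $U$ to contain exactly $z(v)=x(v)-y_0(v)$ balls from each bin $v\in S$, where the $z(v)$ are nonnegative and sum to $t$. If this is possible, then $x(v)\le\lambda+2gn+t$ on $S$, and the probability is
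\[
\binom mt^{-1}\prod_{v\in S}\binom{x(v)}{z(v)}\le(1+o(1))\,n^{-t}\frac{t!}{(u!)^h}\le(1+o(1))\,e\sqrt t\,2^{-t}(2\pi u)^{-h/2}.
\]
The last step uses $t!\le e\sqrt t\,(t/e)^t$ and $u!\ge\sqrt{2\pi u}\,(u/e)^u$. We sum over $y_0$, using~\eqref{eq:N} and $9eg/\sqrt{2\pi u}\le1/e$. This gives
\[
\Pr(F_{\rm in})\le(1+o(1))\,e\sqrt t\,2^{-t}e^{-h}.
\]
Compare this with~\eqref{eq:in-lower}. Since $u\le n/18$ and $\sqrt t\le n/6$,
\[
\alpha\le(1+o(1))\,\frac{en}6\,e^{-5n/18}\le e^{-n/4}
\]
for all sufficiently large $m$.
\end{proof}

\end{document}
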